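\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\zb}{{\bar z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\newcommand{\step}[2]{\medskip\noindent\textit{#1 step. #2}\par}
\newcommand{\announce}[2]{\medskip\noindent\textbf{Theorem #1.} \textit{#2}\medskip}

\title{Twistor lifts and the integrability of Jacobi fields\\ along harmonic $2$-spheres}
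\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Jacobi fields} are the solutions of the linearized harmonic map equation. For surfaces in $4$-manifolds, and away from degenerate points, Simões lifted the isotropic ones to first-order deformations of horizontal holomorphic curves in the \emph{twistor space}. In the first part of this paper we extend his theorem to every even dimension and across isolated degenerate points, under a curvature condition which is necessary and sufficient.

In the second part we pass from first-order deformations to actual ones, for harmonic maps from $S^2$ to spheres and complex projective spaces of any dimension. Along a linearly full map, every Jacobi field is integrable. Along an arbitrary map, a Jacobi field is integrable if and only if it is integrable to second order. We also obtain exact formulae for the index and the nullity.
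\end{abstract}

\section*{Introduction}

A \emph{Jacobi field} along a harmonic map $\varphi$ is the initial velocity of a variation $\varphi_t$ whose tension field is $O(t^2)$. It is \emph{integrable to second order} if the variation can be chosen with tension field $O(t^3)$, and \emph{integrable} if it can be chosen to consist of harmonic maps. For compact real-analytic manifolds, all Jacobi fields along $\varphi$ are integrable exactly when the nearby harmonic maps form a manifold whose tangent space at $\varphi$ is the space of Jacobi fields (\cite{AS}, see \cite[\S1.2]{LW2}). We write $\ind\varphi$ and $\nul\varphi$ for the real index and nullity of the energy. A map is \emph{full} if its image lies in no proper great sphere or projective subspace.

For maps from $S^2$, all Jacobi fields are integrable when the target is $S^2$ (\cite{GW}) or $\CP^2$ (\cite{LW1}). This fails for some non-full maps to $S^3$ and $S^4$ (\cite{LW2}). For full maps to $S^4$, integrability or smoothness of the space of maps was known in low degree (\cite{BW}, \cite{BF}) and at immersions (\cite{MU}, \cite{LW2}). Fernández \cite{Fe} proved that the space of harmonic maps $S^2\to S^{2n}$ of area $4\pi d$ has complex dimension $2d+n^2$. Recently, index, nullity and integrability were settled for the $2$-spheres of constant curvature, by Ball and Madnick in spheres \cite{BM1} and by Cui and Huang in projective spaces \cite{CH}. For general full maps to $S^{2n}$, lower bounds for the index were given by Ejiri \cite{E1} and Karpukhin \cite{Ka}. Ball and Madnick \cite{BM2} found two-sided bounds for the index and the area nullity, which coincide when certain associated curves are unbranched.

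Simões \cite[Chapter V]{Si} developed a general twistorial framework for these questions. His concluding theorem (\cite[\S V.2.4]{Si}) concerns a variation of a surface in a $4$-manifold which is harmonic and real isotropic to first order. Near a point where $\partial_z\varphi$ and $\partial_z^2\varphi$ are independent, it provides a twistor lift which is $\J^1$ and $\J^2$-holomorphic to first order. Global lifts of this kind were constructed for full $2$-spheres in $S^4$ in \cite{LW2}, and in $S^{2n}$ in \cite{Ka}. In Section \ref{sec:lifts} we extend Simões' theorem to all even dimensions, allowing isolated degenerate points (Theorem \ref{thm:lift}).

A first-order lift does not by itself produce a deformation. In Section \ref{sec:curves} we show that full horizontal rational curves are unobstructed. This is the key result of the paper, and in Section \ref{sec:full} it yields the following.

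\announce{\ref{thm:full}}{Let $\varphi$ be a full harmonic map from $S^2$ to $S^{2n}$ or to $\CP^p$. Then every Jacobi field along $\varphi$ is integrable, and the harmonic maps near $\varphi$ form a manifold. If the target is $S^{2n}$ and the area is $4\pi d$, then
\[\ind\varphi=(n-1)(4d-n),\qquad \nul\varphi=4d+2n^2 .\]}

No restriction is placed on the degree or on the branching, and there are similar formulae for $\CP^p$. In Section \ref{sec:nonfull} we drop the hypothesis of fullness.

\announce{\ref{thm:second}}{A Jacobi field along a harmonic map from $S^2$ to $S^m$ or to $\CP^m$ is integrable if and only if it is integrable to second order.}

We make the second-order conditions explicit, determine the maps along which all Jacobi fields are integrable, and compute the index and nullity of every map.

Several ingredients come from earlier work. Holomorphic deformations of a twistor lift were used to produce negative directions for the second variation in \cite{E1} and \cite{MU}. Section \ref{sec:nonfull} uses Calabi's holomorphic differentials \cite{Ca}, which Wood \cite{Wo} treated to first order. It also builds on the relation between extra eigenfunctions and the collapse of full maps under one-parameter groups, due to Ejiri and Kotani (\cite{E2}, \cite{Ko}; see also \cite{MR}, \cite{LW2}).

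\section{Twistor lifts to first order}\label{sec:lifts}

In this section $M$ is a connected Riemann surface, $N^{2n}$ is an oriented Riemannian manifold with curvature tensor $R$, and $\varphi:I\times M\to N$ is a smooth family of maps $\varphi_t$. We extend the metric complex bilinearly and put
\[e_r=\nabla_{\partial_z}^{\,r-1}\partial_z\varphi_t\qquad(r\geq1).\]
The family is \emph{harmonic to first order} if $\nabla_{\partial_\zb}e_1=O(t^2)$. It is \emph{real isotropic to first order} if $\langle e_r,e_s\rangle=O(t^2)$ for all $r,s$.

A lift $\psi$ of $\varphi$ to one of the twistor spaces $\Sigma^\pm N$ is a family of Hermitian structures $J_t$ on $\varphi_t^{-1}TN$. The vertical part of $d\psi_t$ is $\nabla J_t$. The almost complex structures $\J^1$ and $\J^2$ agree on horizontal vectors and are opposite on vertical ones. Hence $\psi$ is both $\J^1$ and $\J^2$-holomorphic to first order, in the sense of \cite{Si}, precisely when
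\begin{equation}\label{eq:firstorder}
J_te_1=ie_1+O(t^2),\qquad \nabla J_t=O(t^2),
\end{equation}
where $\nabla$ differentiates along $M$.

\begin{theorem}[Lifts in all even dimensions]\label{thm:lift}
Let $\varphi$ be harmonic and real isotropic to first order. Suppose that the zero set $S$ of $e_1\wedge\dots\wedge e_n|_{t=0}$ is discrete. Then $\varphi$ has a lift to $\Sigma^+N$ or $\Sigma^-N$ satisfying \eqref{eq:firstorder} on the whole of $M$ if and only if
\begin{equation}\label{eq:curv}
\langle R(\bar e_1,e_1)e_r,e_s\rangle=O(t^2)\qquad(1\le r,s\le n).
\end{equation}
The lift is unique to first order. Condition \eqref{eq:curv} always holds if $n=2$ or if $N$ has constant curvature.
\end{theorem}

The lifting theorem of \cite[\S V.2.4]{Si} is the case $n=2$, $S=\emptyset$.

\begin{proof}
\step{1st}{The lift away from $S$.}
We calculate modulo $t^2$. On $M\setminus S$ the span $P$ of $e_1,\dots,e_n$ is maximal isotropic, so it is the $(1,0)$-space of a Hermitian structure $J_t$. Any lift satisfying \eqref{eq:firstorder} has all the $e_r$ in its $(1,0)$-space, and so equals this one.

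It remains to decide when $P$ is parallel. Isotropy gives $\nabla_{\partial_z}P\subseteq P$. Moreover,
\[\nabla_{\partial_\zb}e_1=0,\qquad \nabla_{\partial_\zb}e_{r+1}=\nabla_{\partial_z}\nabla_{\partial_\zb}e_r+R(\bar e_1,e_1)e_r .\]
Condition \eqref{eq:curv} says that $R(\bar e_1,e_1)$ preserves $P$. If it holds, induction gives $\nabla_{\partial_\zb}P\subseteq P$. Conversely, the curvature preserves every parallel subbundle.

In constant curvature, each term in \eqref{eq:curv} has a factor $\langle e_1,e_r\rangle$ or $\langle e_1,e_s\rangle$, and so vanishes. If $n=2$, skew-symmetry leaves only
\[\langle R(\bar e_1,e_1)e_1,e_2\rangle=\langle\nabla_{\partial_\zb}e_2,e_2\rangle=\tfrac12\partial_\zb\langle e_2,e_2\rangle=0 .\]

\step{2nd}{Extension across $S$.}
Identify $\varphi_t^{-1}TN$ with $\varphi_0^{-1}TN$ by parallel transport in $t$. The connections become $\nabla+t\omega+O(t^2)$, with $\omega$ smooth on all of $M$. Write $J_t=J_0+tA+O(t^2)$ off $S$. Then
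\[\nabla J_0=0,\qquad \nabla A+[\omega,J_0]=0 ,\]
so the pair $(J_0,A)$ is parallel for a connection which is smooth on $M$.

Around a point of $S$, trivialize this connection along radii. The parallel section then depends only on the angle, and its angular derivative is $O(\rho)$ on the circle of radius $\rho$. It is therefore constant, so $J_0$ and $A$ extend smoothly.

The endomorphism $B=\frac12J_0A$ is skew-symmetric and satisfies $[B,J_0]=A$. Thus $e^{tB}J_0e^{-tB}$ is a global lift. It satisfies \eqref{eq:firstorder} off $S$, and hence everywhere. Uniqueness also extends by continuity.
\end{proof}

\section{Horizontal rational curves}\label{sec:curves}

From now on the domain is $S^2$, with canonical bundle $K$. We treat projective spaces and spheres together.

\subsection{The twistor description}

Let $V=\C^{p+1}$, with Hermitian product $(\,,)$. We use $\perp$ for Hermitian orthogonal complements and $\circ$ for complements with respect to the standard bilinear form.

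A map $\varphi:S^2\to\mathbb P(V)$ is a line subbundle $L$ of the trivial bundle $V$. We regard the inclusion of $L$ as a section $\Phi$ of $L^*\otimes V$, and denote by $\nabla$ the connection on $L^*$ induced by orthogonal projection.

Let $\F=\F_k(V)$ be the manifold of flags $W\subset Y\subseteq V$ with $\dim W=k$ and $\dim Y=k+1$, and put $r=p-k$. A holomorphic curve $\psi=(W,Y):S^2\to\F$ is \emph{horizontal} if $\partial_zW\subseteq Y$. We call it \emph{full} if no non-zero constant vector lies in every $W(z)$ or in every $Y(z)^\perp$. We write $a=-\deg W$ and $b=-\deg Y$.

\begin{theorem}[Eells--Wood \cite{EW}]\label{thm:EW}
If $(W,Y)$ is a horizontal holomorphic curve, then $L=Y\cap W^\perp$ is a harmonic map. Every full harmonic map $S^2\to\mathbb P(V)$ arises in this way. For such a map, off a finite set, $\nabla_\zb\Phi,\dots,\nabla_\zb^k\Phi$ give a basis of $W$ and $\nabla_z\Phi,\dots,\nabla_z^r\Phi$ give a basis of $Y^\perp$.
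\end{theorem}

The lift of a full map is full, since a constant vector in $W$ or in $Y^\perp$ would be orthogonal to $L$.

A non-constant harmonic map $S^2\to S^m$ is full in some great sphere $S^{2n}$, and has area $4\pi d$ with $d\in\mathbb Z$ (\cite{Ca}, \cite{Ba}). We compose it with the totally geodesic immersion $S^m\to\mathbb RP^m\subset\CP^m$. Then
\[p=2n,\qquad k=r=n,\qquad Y=W^\circ,\qquad a=b=2d .\]
Such flags are the fixed points of the holomorphic involution $\iota(W,Y)=(Y^\circ,W^\circ)$. This involution preserves horizontality and covers complex conjugation on $\CP^{2n}$. We call this the \emph{real case}. Since $S^2$ is simply connected, variations in $\mathbb RP^m$ lift to $S^m$.

Give $W$, $L$, $Y^\perp$ the degrees $-1,0,1$. This induces orthogonal gradings of the trivial bundles $V^*$ and $\g$, where $\g=\operatorname{End}V$, or $\g=\mathfrak{so}(V)$ in the real case. Because $\psi$ is horizontal and holomorphic, each of these graded bundles $\V$ satisfies
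\begin{equation}\label{eq:grading}
\partial_z\V_j\subseteq\V_j\oplus\V_{j+1},\qquad \partial_\zb\V_j\subseteq\V_j\oplus\V_{j-1}.
\end{equation}
We give $\V_2$ the holomorphic structure of $\V/\V_{\le1}$.

The pull-back by $\psi$ of the holomorphic tangent bundle of $\F$ (in the real case, of its fixed locus) is $T=\g/\g_{\le0}$. For $\g=\operatorname{End}V$ we have $\g_2=\Hom(W,V/Y)$. Varying $\psi$ locally to $(1+tA)\psi$ shows that the linearization of horizontality is
\begin{equation}\label{eq:D}
D:H^0(T)\to H^0(K\otimes\g_2),\qquad D(A\bmod\g_{\le0})=\partial A\bmod\g_{\le1}.
\end{equation}

\subsection{Vanishing of the obstructions}

\begin{theorem}[Full curves are unobstructed]\label{thm:onto}
If $\psi:S^2\to\F$ is a full horizontal holomorphic curve, then $D$ is surjective. The same holds in the real case.
\end{theorem}

\begin{proof}
The involution $\iota$ acts by $A\mapsto-A^\top$, which commutes with $D$. The real case therefore follows by taking invariant parts, and we assume $\g=\operatorname{End}V$. We may also assume $k,r\geq1$, as otherwise $\g_2=0$.

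\step{1st}{The local form of $D$.}
Put $Q=V/W$. Locally, choose holomorphic frames $\ell$ of the annihilator of $W$ in $Y^*$ and $\lambda$ of $Y/W\subset Q$, such that $\ell\otimes\lambda$ is the canonical map $Y\to Q$. Then
\[T=(Y^*\otimes Q)/\C(\ell\otimes\lambda).\]
Near any point, choose constant subspaces of $V$ complementary to $Y$ and to $W$. They identify $Y$ with a constant quotient of $V$, and $Q$ with a constant subspace of $V$. A prime will denote the $z$-derivative in these trivializations and in those they induce.

By horizontality, $w'=\partial_zw$ for sections $w$ of $W$. Likewise $q'\equiv\partial_z\tilde q \pmod Y$ for any lift $\tilde q$ of a section $q$ of $Q$. Consequently
\[Du=(u'|_W\bmod Y)\,dz .\]
Taking local primitives shows that $D$ is a surjective map of sheaves. Its kernel $\N$, a sheaf of complex vector spaces, is defined by
\begin{equation}\label{eq:kernel}
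u'\in\ell\otimes Q+Y^*\otimes\lambda .
\end{equation}
By the long exact sequence, it suffices to prove $H^1(S^2,\N)=0$.

\step{2nd}{The osculating frames.}
The Wronskian of $\ell$ is not identically zero. Otherwise there would be a local section $y\neq0$ of $Y$ with $y'=0$ and $\ell(y)=0$. It would lie in $W$, so $\partial_zy=0$. By analytic continuation $W$ would contain a constant vector, against fullness.

Similarly, if the Wronskian of $\lambda$ vanished, there would be a local section $\mu\ne0$ of $Q^*\subseteq V^*$ with $\mu'=0$ and $\mu(Y)=0$. Then $\partial_z\mu$ would vanish on $W$, by horizontality, and on the chosen complement of $W$. So $\mu$ would be a constant covector annihilating $Y$, again against fullness.

Changing the complements alters the derivative on $Y^*$ by a term with values in $\C\ell$, and that on $Q$ by a term with values in $\C\lambda$. Thus, under a change of the complements, of the pair $(\ell,\lambda)$, and of the coordinate from $z$ to $\zeta$,
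\begin{equation}\label{eq:change}
\ell^{(i)}\otimes\lambda^{(j)}\ \longmapsto\ (dz/d\zeta)^{i+j}\,\ell^{(i)}\otimes\lambda^{(j)}+\cdots ,
\end{equation}
where the dots are terms with indices $(i',j')\ne(i,j)$, $i'\le i$, $j'\le j$. In particular there is a finite set $S\subset S^2$ off which $\ell,\dots,\ell^{(k)}$ is a frame of $Y^*$ and $\lambda,\dots,\lambda^{(r)}$ is a frame of $Q$.

\step{3rd}{The leading coefficient of a solution.}
Write a local section of $\N$ as
\[u=\sum_{0\le i\le k,\ 0\le j\le r}c_{ij}\,\ell^{(i)}\otimes\lambda^{(j)} .\]
The $c_{ij}$ are meromorphic, with poles only in $S$, and $c_{00}$ is immaterial. Call $i+j$ the \emph{level} of a term, and let $\N_s$ be the subsheaf of solutions with no terms of level greater than $s$. By \eqref{eq:change} this gives a globally defined filtration
\[0=\N_0\subseteq\N_1\subseteq\dots\subseteq\N_p=\N .\]

Let $u\in\N_s$ with $s\geq1$. When $\ell^{(k+1)}$ and $\lambda^{(r+1)}$ are expressed in the frames, the terms of $u'$ containing them have level at most $s$. So, for $i+j=s+1$, $1\le i\le k$ and $1\le j\le r$, the coefficient of $\ell^{(i)}\otimes\lambda^{(j)}$ in $u'$ is $c_{i-1,j}+c_{i,j-1}$. It vanishes by \eqref{eq:kernel}. Hence
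\[\sigma_s(u)=(-1)^ic_{i,s-i}\,(\partial/\partial z)^s,\qquad \max(0,s-r)\le i\le\min(k,s),\]
does not depend on $i$. By \eqref{eq:change}, $\sigma_s$ is a well-defined map from $\N_s$ to the sheaf of meromorphic sections of $K^{-s}$ with poles only in $S$. Its kernel is $\N_{s-1}$.

\step{4th}{(Fundamental step) Every holomorphic leading coefficient occurs.}
Let $\xi$ be a holomorphic function near any point, possibly a point of $S$. Put
\[u=\sum_{i=0}^s(-1)^i\,\ell^{(i)}\otimes(\xi\lambda)^{(s-i)} .\]
This section is holomorphic. As in Lagrange's identity, its derivative telescopes:
\[u'=\ell\otimes(\xi\lambda)^{(s+1)}+(-1)^s\,\ell^{(s+1)}\otimes\xi\lambda .\]
So $u$ satisfies \eqref{eq:kernel}. When expressed in the frames, the summands with $i>k$ or $s-i>r$ have level less than $s$. Each other summand equals $(-1)^i\xi\,\ell^{(i)}\otimes\lambda^{(s-i)}$ plus terms of lower level. Therefore $u\in\N_s$ and $\sigma_s(u)=\xi\,(\partial/\partial z)^s$.

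\step{5th}{Conclusion of the proof.}
By the last two steps, $\N_s/\N_{s-1}$ contains $\mathcal O(K^{-s})$ as a subsheaf, and the quotient is supported on the finite set $S$. Both this quotient and $\mathcal O(K^{-s})=\mathcal O(2s)$ have vanishing $H^1$. Hence $H^1(\N_s/\N_{s-1})=0$ for $1\le s\le p$, and so $H^1(\N)=0$.
\end{proof}

\begin{corollary}\label{cor:manifold}
Near a full curve $\psi$, the horizontal holomorphic curves form a complex manifold with tangent space $\ker D$. The same holds in the real case.
\end{corollary}

\begin{proof}
As $T$ is a quotient of a trivial bundle, $H^1(T)=0$. So the holomorphic curves near $\psi$ form a complex manifold with tangent space $H^0(T)$.

The bundles $W^*$ and $V/Y$ are also quotients of trivial bundles, and by fullness their duals have no sections. They are thus sums of line bundles of positive degree, which gives
\begin{equation}\label{eq:H1}
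H^1(K\otimes\g_2)=0,\qquad H^1(K\otimes W^*)=0 .
\end{equation}
The spaces $H^0(K\otimes\g_2)$ therefore form a holomorphic vector bundle near $\psi$. The horizontal curves are the zeros of its section $\partial|_W\bmod Y$, whose derivative at $\psi$ is $D$. Now apply Theorem \ref{thm:onto} and the implicit function theorem. In the real case, take the fixed submanifold of $\iota$.
\end{proof}

\section{The case of full maps}\label{sec:full}

To compare $D$ with the second variation we use one identity, which will serve again for non-full maps.

\subsection{Fundamental lemma}

Let $\V=\bigoplus_{j\le2}\V_j$ be an orthogonal grading of a trivial Hermitian bundle over $S^2$ which satisfies \eqref{eq:grading}. Assume that $\V_2$ contains no non-zero constant section. As in \eqref{eq:D}, $\partial$ induces a map
\[D:H^0(\V/\V_{\le0})\to H^0(K\otimes\V_2).\]
On smooth sections $x$ of $\V_1$ consider the Hermitian form
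\[q(x)=\|(x_z)_1\|^2-\|(x_\zb)_0\|^2 .\]
Here numerical subscripts denote components, and the norms are $L^2$ norms of the corresponding $1$-forms. Dimensions in the next lemma are complex.

\begin{lemma}[Fundamental lemma]\label{lem:fund}
The map $u\mapsto u_1$ embeds $\ker D$ in $\ker q$. If $c$ is the codimension of its image, then $c\le\dim\coker D$ and
\[\rank D\le\ind q\le\rank D+\dim\coker D-c .\]
\end{lemma}

\begin{proof}
Identify $\V/\V_{\le0}$ with $\V_1\oplus\V_2$. For a smooth section $u=x+y$, the Cauchy--Riemann operator is $\bar\partial u=(u_\zb)_{\geq1}\,d\zb$, and $Du=(u_z)_2\,dz$. Integration by parts gives $\|u_z\|=\|u_\zb\|$. By \eqref{eq:grading}, this reads
\begin{equation}\label{eq:identity}
q(x)=\|\bar\partial u\|^2-\|Du\|^2\qquad\text{for every choice of }y .
\end{equation}
Polarizing shows that $x\in\ker q$ whenever $u\in\ker D$. If in addition $x=0$, then $u_\zb=0$, so $u$ is a constant section of $\V_2$ and vanishes. For holomorphic $u$ we have $q(x)=-\|Du\|^2$, whence $\ind q\geq\rank D$.

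The operator $y\mapsto Dy$ on sections of $\V_2$ is elliptic, and the orthogonal complement of its image is $H^0(K\otimes\V_2)$. Let $\varrho(x)$ be the orthogonal projection of $Dx$ to that space. For each $x$ we can then choose $y$ so that $Du=\varrho(x)$. By \eqref{eq:identity}, $q\geq0$ on $\ker\varrho$. Also, an element of $\ker q$ comes from $\ker D$ exactly when it lies in $\ker\varrho$. Thus $c=\dim\varrho(\ker q)$.

Let $x\in\ker q$, and choose $y$ as above. Pairing $u$ with holomorphic sections in the polarized form of \eqref{eq:identity} shows that $\varrho(x)$ is orthogonal to the image of $D$. So $c\le\dim\coker D$. Finally, $q\geq0$ on $\ker\varrho+\ker q$, which has codimension at most $h^0(K\otimes\V_2)-c$. This gives the upper bound.
\end{proof}

\subsection{Integrability, index and nullity}

\begin{theorem}[Jacobi fields along full maps]\label{thm:full}
Let $\varphi$ be a full harmonic map from $S^2$ to $\CP^p$ or to $S^{2n}$, with twistor lift $\psi$. Every Jacobi field along $\varphi$ is the projection of a unique element of $\ker D$, and that element is tangent to a family of horizontal holomorphic curves. In particular, all Jacobi fields are integrable, and the harmonic maps near $\varphi$ form a manifold of dimension $\nul\varphi$. For $\CP^p$,
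\[\ind\varphi=2(ra+kb-kr),\qquad \nul\varphi=2\big(a+b+(r-k)(b-a)+p+2kr\big).\]
For $S^{2n}$, if $\varphi$ has area $4\pi d$,
\[\ind\varphi=(n-1)(4d-n),\qquad \nul\varphi=4d+2n^2 .\]
\end{theorem}

\begin{proof}
The target is a compact symmetric space. Vector fields along $\varphi$ are thus the sections $v=x-x^*$ of $\g_1\oplus\g_{-1}$, with $x\in\Gamma(\g_1)$. A section $u$ of $T$ projects to $u_1-u_1^*$.

The component of $dv$ of odd degree is the covariant derivative of $v$, and that of even degree is $\pm[d\varphi,v]$. With the metric induced by the trace form, $\langle R(v,X)X,v\rangle=|[X,v]|^2$. Since $v_z=x_z-(x_\zb)^*$, the second variation is a positive constant times
\[\|(v_z)_{\rm odd}\|^2-\|(v_z)_{\rm even}\|^2=\|(x_z)_1\|^2+\|(x_\zb)_1\|^2-\|(x_z)_2\|^2-\|(x_\zb)_0\|^2 .\]
By \eqref{eq:identity} with $y=0$, this equals $2q(x)$.

By fullness, $\g_2$ contains no non-zero constant section. Lemma \ref{lem:fund} and Theorem \ref{thm:onto} now give
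\[\ker q\cong\ker D,\qquad \ind q=h^0(K\otimes\g_2).\]
Integrability follows from Corollary \ref{cor:manifold} and Theorem \ref{thm:EW}. The manifold statement then follows from the criterion of \cite{AS} recalled in the Introduction.

By \eqref{eq:H1}, $H^1(T)=0$ and the Riemann--Roch theorem,
\[\tfrac12\ind\varphi=\deg\g_2-\rank\g_2,\qquad \tfrac12\nul\varphi=\deg\g_1+\rank\g_1+2\rank\g_2 .\]
For $\CP^p$ we have $\deg L=a-b$, and
\[\g_1=(W^*\otimes L)\oplus(L^*\otimes V/Y),\qquad \g_2=W^*\otimes V/Y .\]
These have ranks $p$ and $kr$, and degrees $a+b+(r-k)(b-a)$ and $ra+kb$. In the real case $\g_1=W^*$ and $\g_2=\Lambda^2W^*$, with ranks $n$ and $n(n-1)/2$, and degrees $2d$ and $2d(n-1)$. Substitution gives the formulae.
\end{proof}

\section{The case of non-full maps}\label{sec:nonfull}

Jacobi fields along constant maps are constant, hence integrable. So let $\varphi$ be a non-constant harmonic map to $\CP^m=\mathbb P(V\oplus V_1)$ which is full in $\mathbb P(V)$, where $V\perp V_1$. In the real case the target is $S^m$, the spaces $V$ and $V_1$ are complexifications of real subspaces, and vector fields along $\varphi$ are real.

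\subsection{Normal Jacobi fields}

On sections of $L^*$ consider the self-adjoint elliptic operator
\[\LL=\nabla_\zb\nabla_z+|\nabla_z\Phi|^2=\nabla_z\nabla_\zb+|\nabla_\zb\Phi|^2 .\]
The harmonic map equation is $\LL\Phi=0$. Put $E=\ker\LL$, and let $E_0\subseteq E$ be the $(p+1)$-dimensional space spanned by the components of $\Phi$.

The second variation splits into parts tangent and normal to $\mathbb P(V)$. Linearizing $\LL\Phi=0$ shows that the normal Jacobi operator is a positive multiple of $-\LL$. Thus the Jacobi fields are the sums
\[v=v^\top+f,\]
where $v^\top$ is a Jacobi field in $\mathbb P(V)$ and $f\in E\otimes V_1$.

Let $S$ be the finite set of Theorem \ref{thm:EW}, together with $\infty$, and use the standard coordinate $z$ on $S^2\setminus S$. There are unique operators
\[P'=\nabla_z^{r+1}-\sum_{j=1}^rc_j'\nabla_z^j,\qquad P''=\nabla_\zb^{k+1}-\sum_{j=1}^kc_j''\nabla_\zb^j\]
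with $P'\Phi=P''\Phi=0$. Put $E'=E\cap\ker P''$ and $E''=E\cap\ker P'$.

\begin{lemma}\label{lem:normal}
Let $h\in E$.

\textup{(i)} $\nabla_\zb P'h=0$ and $\nabla_zP''h=0$.

\textup{(ii)} $E'\cap E''=E_0$.

\textup{(iii)} The $V^*$-valued form $\alpha=\nabla_zh\;\Phi^*\,dz+h\,(\nabla_z\Phi)^*\,d\zb$ is closed. If $\beta$ is a primitive and $\gamma=h\Phi^*-\beta$, then
\begin{equation}\label{eq:beta}
\beta_z(W)=0,\qquad\beta_\zb(Y)=0,\qquad\gamma_z(W^\perp)=0,\qquad\gamma_\zb(Y^\perp)=0 .
\end{equation}
Moreover $h=\beta\Phi+\gamma\Phi$, with $\beta\Phi\in E'$ and $\gamma\Phi\in E''$.
\end{lemma}

\begin{proof}
Commute derivatives and use $\LL h=0$. For $j\geq1$ this expresses $\nabla_\zb\nabla_z^jh$ as a combination of $h,\dots,\nabla_z^{j-1}h$, with coefficients independent of $h$. So $\nabla_\zb P'h$ is such a combination of $h,\dots,\nabla_z^rh$. It vanishes for $h=\Phi$, and $\Phi,\dots,\nabla^r_z\Phi$ are independent, so the coefficients are zero. The argument for $P''$ is symmetric. This proves (i).

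If $P'h=P''h=0$, then the $p+1$ sections $h,\nabla_zh,\dots,\nabla_z^rh,\nabla_\zb h,\dots,\nabla_\zb^kh$ satisfy a linear system prescribing both their first derivatives. As $S^2\setminus S$ is connected, $\dim(E'\cap E'')\le p+1$. This proves (ii).

For any section $h$ of $L^*$, direct differentiation gives
\begin{equation}\label{eq:dalpha}
d\alpha=\LL h\;\Phi^*\,d\zb\wedge dz .
\end{equation}
We also have $\gamma_z=h(\nabla_\zb\Phi)^*$ and $\gamma_\zb=\nabla_\zb h\;\Phi^*$. Since $\nabla_z\Phi$ lies in $Y^\perp$ and $\nabla_\zb\Phi$ in $W$, we obtain \eqref{eq:beta}. It follows that
\[\nabla_\zb^j(\beta\Phi)=\beta\nabla_\zb^j\Phi,\qquad \nabla_z\nabla_\zb(\beta\Phi)=\beta\nabla_z\nabla_\zb\Phi ,\]
so $\beta\Phi\in E'$. In the same way $\gamma\Phi\in E''$.
\end{proof}

\subsection{The second-order criterion}

Given $v=v^\top+f$, let $U',U''\subseteq V_1$ be the subspaces spanned by the values of $P'f$ and $P''f$ respectively. Let $\dot\LL$ be the derivative of $\LL$ along $v^\top$, the line bundles being identified by parallel transport.

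\begin{theorem}[Integrable Jacobi fields]\label{thm:second}
For a Jacobi field $v=v^\top+f$ along a harmonic map from $S^2$ to $\CP^m$ or to $S^m$, the following conditions are equivalent:

\textup{(i)} $v$ is integrable.

\textup{(ii)} $v$ is integrable to second order.

\textup{(iii)} $U'\perp U''$, and $\dot\LL f$ is $L^2$-orthogonal to $E\otimes V_1$.
\end{theorem}

For spheres $U''=\overline{U'}$. Condition (iii) then says that $U'$ is isotropic and that $\int\langle d\varphi,dv^\top\rangle fh=0$ for all $h\in E$.

\begin{proof}
Clearly (i) implies (ii). The first two steps show that (ii) implies (iii), and the remaining ones that (iii) implies (i). By the Fredholm alternative, the second condition in (iii) says that, along a variation in $\mathbb P(V)$ tangent to $v^\top$, there is a family $f_t$ with
\begin{equation}\label{eq:extend}
f_0=f,\qquad\LL_tf_t=O(t^2).
\end{equation}

\step{1st}{Isotropy to second order.}
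Let $\Phi_t$ be a variation tangent to $v$ with $\LL_t\Phi_t=O(t^3)$. We claim that
\begin{equation}\label{eq:eta}
\eta_{ij}:=(\nabla_z^i\Phi_t,\nabla_\zb^j\Phi_t)=O(t^3)\qquad(i+j\geq1).
\end{equation}
We have $\eta_{10}=\eta_{01}=0$. Work modulo $t^3$, and suppose that the claim holds for $i+j<s$, where $s\ge2$.

The identity $\partial_z\eta_{ij}=\eta_{i+1,j}+\eta_{i,j+1}$ shows that all the $\eta_{ij}$ with $i+j=s$ agree up to sign. By the induction hypothesis, $\eta_{s-1,1}\,dz^s$ is independent of the coordinate. The harmonic map equation expresses $\partial_\zb\eta_{s-1,1}$ as a combination of $\eta_{s-1,0}$ and the $\eta_{j1}$ with $j\le s-2$, all of which vanish. So the coefficients of $1,t,t^2$ in $\eta_{s-1,1}\,dz^s$ are holomorphic differentials on $S^2$, and hence zero.

\step{2nd}{Necessity of \textup{(iii)}.}
Write the $V_1$-component of $\Phi_t$ as $tf_t$. The $V$-component has norm $1+O(t^2)$. It defines a variation in $\mathbb P(V)$ tangent to $v^\top$, whose operator agrees with $\LL_t$ modulo $t^2$. The $V_1$-component of $\LL_t\Phi_t=O(t^3)$ therefore gives \eqref{eq:extend}.

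Next apply $P'$ and $P''$ to $\Phi_t$, keeping their coefficients fixed but using the connection at time $t$. For some $V$-valued sections $y'$, $y''$ we get
\[P'\Phi_t=t(y'+P'f)+O(t^2),\qquad P''\Phi_t=t(y''+P''f)+O(t^2).\]
By \eqref{eq:eta}, $\nabla_z^iy'$ is orthogonal to every $\nabla_\zb^j\Phi$ with $j\geq0$, and so lies in $Y^\perp$. Likewise $\nabla_\zb^jy''$ lies in $W$. The coefficient of $t^2$ in
\[(\nabla_z^iP'\Phi_t,\nabla_\zb^jP''\Phi_t)=O(t^3)\]
now gives $(\nabla_z^iP'f,\nabla_\zb^jP''f)=0$ for all $i,j\geq0$. By Lemma \ref{lem:normal}(i), the $\nabla_z^iP'f$ at one point span $U'$, and the $\nabla_\zb^jP''f$ span $U''$. Hence $U'\perp U''$.

\step{3rd}{An auxiliary curve.}
Assume (iii). By Theorem \ref{thm:full}, $v^\top$ is tangent to the projection of a family $\psi_t=(W_t,Y_t)$ of horizontal holomorphic curves in $\F_k(V)$. Choose $f_t$ as in \eqref{eq:extend}. In this step we calculate modulo $t^2$.

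By \eqref{eq:dalpha}, the construction of Lemma \ref{lem:normal}(iii) applies to $f_t$. It gives maps $\beta_t,\gamma_t:S^2\to\Hom(V,V_1)$ satisfying \eqref{eq:beta}. We normalize them by $\beta_t=\gamma_t$ at a base point $z_0$.

Let $\Pi',\Pi''$ be the orthogonal projections onto $U',U''$. On the orthogonal sum $\tilde V=U''\oplus V\oplus U'$ define
\[B_t=\Pi'\beta_t-\gamma_t^*\Pi''\ \in\ \Hom(V,U')\oplus\Hom(U'',V).\]
By \eqref{eq:beta},
\begin{equation}\label{eq:B}
B_z(W)=0,\qquad B_z(U'')\subseteq Y,\qquad B_\zb(Y)=0,\qquad B_\zb(U'')\subseteq W .
\end{equation}
Thus $B_zB_\zb=B_\zb B_z=0$, and the $\Hom(U'',U')$-valued form $B\,dB$ is closed. Let $C_t$ be its primitive with $C_t(z_0)=\frac12B_t(z_0)^2$. Then $g_t=1+B_t+C_t$ satisfies $dg_t=g_t\,dB_t$.

Embed $\F_k(V)$ in the flag manifold $\tilde\F=\F_{k+\dim U''}(\tilde V)$ by adding $U''$ to both members of a flag. Put
\[\tilde\psi_t=g_t\psi_t=\big(g_t(U''\oplus W_t),\ g_t(U''\oplus Y_t)\big).\]
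By \eqref{eq:B} and $dg=g\,dB$, this family is holomorphic and horizontal modulo $t^2$. So $\tilde\psi_0=(\tilde W,\tilde Y)$ is a horizontal holomorphic curve, and the derivative of $\tilde\psi_t$ at $t=0$ lies in the kernel of its operator $D$.

In the real case, take $\psi_t$ and $f_t$ real. Then $\gamma_t=\bar\beta_t$ and $\Pi''=\overline{\Pi'}$, so $B_t^\top=-B_t$. It follows that $g_tg_t^\top$ is constant, and it equals $1$ at $z_0$. Hence $\tilde\psi_t$ is fixed by $\iota$.

\step{4th}{The auxiliary curve is full.}
We omit the subscript $t=0$. Suppose that a constant vector $u''+x+u'$ lies in $\tilde W$. Then $x+\gamma^*u''\in W$, so $(\gamma\Phi,u'')=-(\Phi,x)$ belongs to $E_0$. Applying $P''$ gives $(P''f,u'')=0$, whence $u''=0$. Then $x\in W$, so $x=0$ because $\psi_0$ is full. Finally $u'=0$.

Suppose instead that $u''+x+u'$ is orthogonal to $\tilde Y$. Then $(y,x)+(\beta y,u')=0$ for all $y\in Y$. So $(\beta\Phi,u')\in E_0$, and applying $P'$ gives $(P'f,u')=0$, whence $u'=0$. Then $x\perp Y$, so $x=0$. Finally $u''=0$, on pairing with $g(U'')$.

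Corollary \ref{cor:manifold} now provides a smooth family $\hat\psi_t$ of horizontal holomorphic curves which agrees with $\tilde\psi_t$ to first order. In the real case it can be taken fixed by $\iota$.

\step{5th}{Collapsing the auxiliary family.}
Let $G$ be the group of all $1+B+C$ with $B\in\Hom(V,U')\oplus\Hom(U'',V)$ and $C\in\Hom(U'',U')$. The stabilizer of a point of $\F_k(V)\subseteq\tilde\F$ contains the opposite unipotent group, as well as $GL(U')$ and $GL(U'')$. Therefore the action $G\times\F_k(V)\to\tilde\F$ is a submersion onto an open set $\Omega$. This set contains the image of $\hat\psi_t$ for small $t$.

For $t\ne0$, let $\Lambda_t$ act as $t^{-1},1,t$ on $U'',V,U'$. It fixes $\F_k(V)$ pointwise, and
\[\Lambda_t(1+B+C)\chi=(1+tB+t^2C)\chi\qquad(\chi\in\F_k(V)).\]
Using local sections of the submersion, we see that $(t,\omega)\mapsto\Lambda_t\omega$ extends holomorphically to $\C\times\Omega$.

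Consequently $\Psi_t=\Lambda_t\hat\psi_t$ is smooth across $t=0$, with $\Psi_0=\psi_0$. Each $\Psi_t$ is horizontal and holomorphic, since linear automorphisms preserve these properties. In the real case $\Lambda_t$ is complex orthogonal, so $\Psi_t$ is fixed by $\iota$.

To first order, $\Psi_t$ agrees with $(1+tB_0)\psi_t$. The harmonic maps obtained by projecting $\Psi_t$ therefore have initial velocity
\[v^\top+\Pi'\beta\Phi+\Pi''\gamma\Phi .\]
This differs from $v$ by $(1-\Pi')\beta\Phi+(1-\Pi'')\gamma\Phi$. Since $P'(\beta\Phi)=P'f$ and $P''(\gamma\Phi)=P''f$, both $P'$ and $P''$ annihilate the difference. By Lemma \ref{lem:normal}(ii) it equals $A\Phi$ for a constant $A:V\to V_1$, which is real in the real case. Composing with the isometries $\exp t(A-A^*)$ gives a family of harmonic maps tangent to $v$.
\end{proof}

\subsection{Corollaries}

Put $\nu'=\dim E'/E_0$ and $\nu''=\dim E''/E_0$. By Lemma \ref{lem:normal}, $\dim E=p+1+\nu'+\nu''$. In the real case $\nu'=\nu''=:\nu$, and $2\nu$ is the number of \emph{extra eigenfunctions} of $\varphi$.

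\begin{corollary}\label{cor:all}
Let $\varphi$ be as above.

\textup{(i)} $\nu'-\nu''=b-a+k-r$.

\textup{(ii)} In $\CP^m$, the index and nullity of $\varphi$ exceed those in Theorem \ref{thm:full} by
\[2(m-p)(a-k-\nu'')\quad\text{and}\quad2(m-p)(p+1+\nu'+\nu'').\]
In $S^m$ they exceed them by $(m-2n)(2d-n-\nu)$ and $(m-2n)(2n+1+2\nu)$.

\textup{(iii)} All Jacobi fields along $\varphi$ are integrable if and only if $m=p$ or $\nu'\nu''=0$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:fund} to $\V=V^*$, for which $\V_1=L^*$, $\V_2=W^*$ and $\V/\V_{\le0}=Y^*$. Here $q$ is the form of $-\LL$, so $\ker q=E$.

The elements of $\ker D$ satisfy the first two conditions in \eqref{eq:beta}, so their images lie in $E'$. Conversely, if $h\in E'$ then $\gamma\Phi\in E'\cap E''=E_0$. Adding a constant to $\beta$, we get $h=\beta\Phi$ with $\beta|_Y\in\ker D$. Hence $\ker D\cong E'$ and $c=\nu''$.

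We have $h^0(Y^*)=b+k+1$ and, by \eqref{eq:H1}, $h^0(K\otimes W^*)=a-k$. Therefore
\[\nu''\le\dim\coker D=\nu'-(b-a+k-r).\]
Replacing $\varphi$ by its complex conjugate interchanges $(a,k,\nu')$ with $(b,r,\nu'')$ and gives the reverse inequality. This proves (i). It also shows that $c=\dim\coker D$, so $\ind q=\rank D=a-k-\nu''$. This proves (ii).

For (iii), the case $m=p$ is Theorem \ref{thm:full}, so let $m>p$. If $\nu'\nu''>0$, choose $h\in E$ with $P'h\ne0$ and $P''h\ne0$. In the real case any real $h\in E\setminus E_0$ will do. For $f=h\otimes e$, with $e\in V_1$ a unit vector (real in the real case), we have $U'=U''=\C e$. By Theorem \ref{thm:second}, $f$ is not integrable.

If $\nu'\nu''=0$, then $U'=0$ or $U''=0$ for every $f$. Moreover, by (i), $\dim E$ has the least value possible for the given $a,b,k,r$. By upper semicontinuity it is constant, for small $t$, along a family of harmonic maps integrating $v^\top$. So every $f$ extends as in \eqref{eq:extend}, and Theorem \ref{thm:second} applies.
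\end{proof}

\begin{corollary}
All Jacobi fields along all harmonic maps $S^2\to\CP^m$ are integrable if and only if $m\le2$.
\end{corollary}

\begin{proof}
The cases $m\le2$ are due to \cite{GW} and \cite{LW1}. By \cite[\S5]{LW2}, there are harmonic maps $S^2\to S^2$ with $\nu>0$ in every degree $d\geq3$. Compose one with $S^2\to\mathbb RP^2\subset\CP^2\subset\CP^m$. Then $p=2$ and $\nu'=\nu''>0$, so for $m\geq3$ Corollary \ref{cor:all}(iii) gives a non-integrable Jacobi field.
\end{proof}

\section{Summary}

For a harmonic map $\varphi:S^2\to S^m$ of area $4\pi d$ which is full in $S^{2n}$ and has $2\nu$ extra eigenfunctions, we have obtained
\begin{align*}
\ind\varphi&=(n-1)(4d-n)+(m-2n)(2d-n-\nu),\\
\nul\varphi&=4d+2n^2+(m-2n)(2n+1+2\nu).
\end{align*}
All its Jacobi fields are integrable exactly when $m=2n$ or $\nu=0$. In every case, the integrable ones are those satisfying the quadratic conditions of Theorem \ref{thm:second}. The same criterion, with corresponding formulae, holds in $\CP^m$.

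For the Veronese maps to $\CP^p$, where $a=k(r+1)$, $b=r(k+1)$ and $\nu'=\nu''=0$, we recover the index $2kr(m+1)$ found in \cite{CH}. For immersions in $S^4$ we recover the index $4d-2$ of \cite{MU}.

Theorem \ref{thm:lift} holds in any genus. The later results use that the domain is $S^2$, and we make no claim about integrability in higher genus.

\end{document}
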